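\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
{\theorembodyfont{\slshape}
  \newtheorem{thm}{Theorem.}[section]
  \newtheorem{lemma}[thm]{Lemma.}
  \newtheorem{prop}[thm]{Proposition.}
  \newtheorem{masterineq}[thm]{Theorem. (Master inequality)}
}
{\theorembodyfont{\rmfamily}
  \newtheorem{remark}[thm]{Remark.}
}
\numberwithin{equation}{section}
\newcommand{\proof}{{\it Proof. }}
\newcommand{\qed}{\nobreak\qquad$\scriptstyle\blacksquare$}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\CC{{\mathcal C}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\e{{\rm e}}
\def\eps{\varepsilon}
\def\Tr{{\rm Tr}\,}
\def\dens{{\rm dens}}
\def\supp{{\rm supp}\,}

\begin{document}

\title{Non-commutative Polynomials of\\ Independent Random Permutations.\\
The Action on $k$-Tuples for $k\le n^{1/2-\eps}$.}
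\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Bordenave and Collins showed that independent uniformly distributed permutations of $n$ points, acting on functions of mean zero, converge strongly to free Haar unitaries. Cassidy extended this to the action on $k$-tuples of distinct points for $k\le n^\alpha$, where $\alpha$ is a small constant. We prove it for every $\alpha<\frac12$. It follows that strong convergence holds simultaneously in all irreducible representations of $S_n$ of dimension between $2$ and $\exp(n^\alpha)$, and that the Schreier graphs on $k$-tuples are almost Ramanujan. In loose analogy with Schultz's treatment of real Gaussian matrices, we show that a first order correction, which is too large to be neglected, is carried by the inner part of the spectrum.
\end{abstract}

\section{Introduction.}

Fix $r\ge2$, let $F$ be the free group on generators $g_1,\dots,g_r$, and let $\lambda$ be its left regular representation. For $n\in\N$, $\sigma=(\sigma_1,\dots,\sigma_r)$ denotes a tuple of independent, uniformly distributed elements of the symmetric group $S_n$. For $w\in F$, $w(\sigma)$ is the permutation obtained by substituting $\sigma_i$ for $g_i$. Given a unitary representation $\pi$ of $S_n$ and $f=\sum_wf(w)w\in\C[F]$, we write
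\[
\pi(f)=\sum_wf(w)\,\pi(w(\sigma)).
\]
This is a non-commutative polynomial in the random matrices $\pi(\sigma_i)$ and their adjoints. Let $X_k$ be the set of ordered $k$-tuples of distinct points of $[n]=\{1,\dots,n\}$. The following representations will be used:
\begin{itemize}
\item[(i)] $\pi_k$ is the permutation representation on $\ell^2(X_k)$.
\item[(ii)] $\pi_k^0$ is the restriction of $\pi_k$ to the functions of mean zero.
\item[(iii)] $V_k\subseteq\ell^2(X_k)$ is the invariant subspace of those functions whose sum over any one coordinate vanishes when the other coordinates are kept fixed.
\end{itemize}

Strong convergence was discovered by Haagerup and Thorbj\o rnsen \cite{HT} for complex Gaussian matrices, and Schultz \cite{Sc} proved it in the real and symplectic cases. For permutations there is the following generalization of Friedman's theorem \cite{Fr}.

{\bf Theorem.} \cite{BC} Let $k\in\{1,2\}$ and $f\in\C[F]$. Then, in probability,
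\begin{equation}\label{BC}
\lim_{n\to\infty}\|\pi_k^0(f)\|=\|\lambda(f)\|.
\end{equation}

It is an open problem how fast $k$ may grow with $n$ in (\ref{BC}). Its importance comes from the case $k=n$, where the Schreier graph on $X_k$ is a random Cayley graph of $S_n$; see the survey \cite{vH}. For fixed $k$, expansion was proved in \cite{FJRST}, and (\ref{BC}) was proved by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, who introduced the polynomial method. Magee and de la Salle \cite{MS} used this method for representations of the unitary groups of quasi-exponential dimension, and their range was enlarged in \cite{CGV}. The closest result to ours is due to Cassidy \cite{Ca}, who obtained (\ref{BC}) for $k\le n^\alpha$ with $\alpha<\frac1{20}$. To our knowledge, refinements of this approach have not gone beyond $\alpha<\frac1{12}$.

We settle the problem for all exponents below $\frac12$:

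{\bf Theorem~A.} Let $0\le\alpha<\frac12$ and $f\in\C[F]$. Then, in probability,
\[
\lim_{n\to\infty}\ \max_{1\le k\le n^\alpha}\big|\,\|\pi_k^0(f)\|-\|\lambda(f)\|\,\big|=0.
\]

{\bf Theorem~B.} Let $0<\alpha<\frac12$ and $f\in\C[F]$. Then, in probability,
\[
\lim_{n\to\infty}\ \max_\pi\big|\,\|\pi(f)\|-\|\lambda(f)\|\,\big|=0,
\]
where $\pi$ runs through the irreducible representations of $S_n$ with $1<\dim\pi\le\exp(n^\alpha)$.

Taking $f=\sum_i(g_i+g_i^{-1})$, for which $\|\lambda(f)\|=2\sqrt{2r-1}$, we get:

{\bf Corollary.} Let $\alpha<\frac12$ and $\eps>0$. With probability tending to one, the following holds for all $k\le n^\alpha$: every non-trivial eigenvalue of the $2r$-regular Schreier graph of $\sigma$ on $X_k$ has modulus at most $2\sqrt{2r-1}+\eps$.

The range $k\ge n^{1/2}$, and in particular the problem for Cayley graphs, is not settled here (cf.\ Remark~\ref{half}).

The argument has a loose parallel in \cite{Sc}. The master equation for real Gaussian matrices contains a term of order $\frac1n$ which cannot be discarded, and Schultz shows that this term is supported by the spectrum of the limit operator. In our setting the role of Gaussian integration by parts is played by multiplication of a generator by a random transposition. This again produces a correction which cannot be discarded, and again we determine where it lives.

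In Section~4 we attach to the outlying eigenvalues a Gibbs state, whose expected mass $M_n$ dominates the probability of an outlier up to a factor $2$. We let $I_n(R)$ denote the response of this state to a transposition, observed on the tuples which come within distance about $R$ of the transposition. The ``master inequality'' (Theorem~\ref{master}) states that
\begin{equation}\label{intro1}
I_n(R)\ge2R\,M_n-o(1).
\end{equation}
On the other hand, this local response is asymptotically orthogonal to the spectral subspace of the outliers. On the rest of the spectrum it can be estimated by a resolvent series, and in Section~5 we obtain
\begin{equation}\label{intro2}
\limsup_{n\to\infty}I_n(R)\le C,
\end{equation}
with $C$ independent of $R$. Hence $M_n\to0$. The orthogonality rests on the delocalization estimates of Section~3, which use information about shorter tuples. We therefore argue by induction on $\alpha$, as explained in Section~2. Theorems~A and~B are proved in Sections~6 and~7.

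Several of the tools have precedents. Resampling the edges on the boundary of a ball is the basic device of Bauerschmidt, Huang and Yau \cite{BHY}; we combine it with Enflo's inequality \cite{En}. Delocalization by finite propagation of polynomials is in the spirit of Brooks and Lindenstrauss \cite{BL}. The passage from subexponential bounds to sharp ones is the power trick of \cite{CHH}, and domination by elements of $\C[F]$ with non-negative coefficients is also used in \cite{MS}. The only random matrix theorem that we use is (\ref{BC}) for $k\le2$.

\section{Reduction to a single polynomial.}

Let $B_L$ be the set of elements of $F$ of length at most $L$, and put $d=2r+1$, so that $|B_L|\le d^L$. For $f\in\C[F]$, $\|f\|_1$ and $\|f\|_2$ are the $\ell^1$- and $\ell^2$-norms of the coefficients, and $|f|=\sum_w|f(w)|w$. By Haagerup's inequality \cite{Ha},
\begin{equation}\label{haag}
\|\lambda(f)\|\le(L+1)^{3/2}\|f\|_2,\qquad(\supp f\subseteq B_L).
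\end{equation}

We abbreviate $w(\sigma)y$ to $wy$. The graph of $\sigma$ has vertex set $[n]$ and, for each $u$ and $i$, an $i$-edge with tail $u$ and head $\sigma_iu$. Distances are measured in this graph, disregarding directions. For $T\subseteq X_q$ put
\[
B_RT=\{wy\,|\,w\in B_R,\ y\in T\},\qquad\dens(T)=|T|/|X_q|.
\]
The set of coordinates of a tuple $x$ is denoted by $[x]$. Functions on $X_k$ are identified with multiplication operators.

\begin{lemma}\label{levels}
For $K\le n$ and $f\in\C[F]$,
\[
\|\pi_K^0(f)\|=\max_{1\le k\le K}\|\pi_k(f)|_{V_k}\|.
\]
In particular, the left-hand side is non-decreasing in $K$.
\end{lemma}

\proof The orthogonal complement of $V_k$ in $\ell^2(X_k)$ is spanned by the $k$ subspaces of functions which are independent of one coordinate. Each of these is a copy of $\ell^2(X_{k-1})$, or of the trivial representation if $k=1$. The trivial representation does not occur in $\pi_K^0$. So by induction, every irreducible constituent of $\pi_K^0$ occurs in one of $V_1,\dots,V_K$. Conversely, each of these spaces embeds into $\pi_K^0$.\qed

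For $0\le\alpha<\frac12$ define a $C^*$-seminorm on $\C[F]$ by
\[
\|f\|_{(\alpha)}=\inf\Big\{c>0\,\Big|\,\lim_{n\to\infty}\P\big(\|\pi^0_{\lfloor n^\alpha\rfloor}(f)\|>c\big)=0\Big\}.
\]
Fix $0<\delta<\frac12$ and $\theta>0$, and put
\[
\kappa=\frac{\theta\delta}{4\log d},\qquad\gamma=\frac\kappa3.
\]
The inductive step is the following theorem. It is essential that $\gamma$ does not depend on $f$ or $L$.

\begin{thm}\label{step}
Let $0\le\alpha\le\frac12-\delta$, and put $\alpha'=\max\{\alpha-\gamma,0\}$. Let $L\ge1$, and let $f=f^*$ be supported in $B_L$. If
\begin{equation}\label{hyp}
\|\lambda(|f|)\|<\tfrac14\e^{-\theta L}\qquad\text{and}\qquad\big\||f|\big\|_{(\alpha')}<\tfrac18,
\end{equation}
then $\|f\|_{(\alpha)}\le1$.
\end{thm}

\begin{prop}\label{reduction}
Theorem~\ref{step} implies that $\|f\|_{(\alpha)}\le\|\lambda(f)\|$ for all $\alpha<\frac12$ and all $f\in\C[F]$.
\end{prop}

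\proof Let $\Theta(\alpha)$ be the infimum of those $t>0$ for which there is a constant $C$ such that
\[
\|f\|_{(\alpha)}\le C\e^{tL}\|f\|_2\qquad\text{whenever }\supp f\subseteq B_L.
\]
By (\ref{BC}) and (\ref{haag}), $\Theta(0)=0$.

Let $\alpha\le\frac12-\delta$, suppose that $\Theta(\alpha')\le\theta$, and let $t>\theta$. For all sufficiently large $L$, every $f=f^*$ supported in $B_L$ with $\|f\|_2\le\e^{-tL}$ satisfies (\ref{hyp}). Theorem~\ref{step} then gives $\|f\|_{(\alpha)}\le1$. Decomposing a general $f$ into real and imaginary parts, we see that $\Theta(\alpha)\le t$. Hence $\Theta(\alpha)\le\theta$.

After finitely many such steps we have $\Theta(\alpha)\le\theta$ for all $\alpha\le\frac12-\delta$. As $\theta$ and $\delta$ were arbitrary, $\Theta(\alpha)=0$ for all $\alpha<\frac12$. Thus, for $f$ supported in $B_L$ and any $t>0$,
\[
\|f\|_{(\alpha)}^{2m}=\|(f^*f)^m\|_{(\alpha)}\le C_t\e^{2tmL}\|(f^*f)^m\|_2\le C_t\e^{2tmL}\|\lambda(f)\|^{2m}.
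\]
Take $2m$'th roots, and let first $m\to\infty$ and then $t\to0$.\qed

In Sections 3 to 5 we fix $\alpha$, $L$ and $f$ as in Theorem~\ref{step}, and $n$ is assumed to be large. Put
\[
K=\lfloor n^\alpha\rfloor,\qquad p=\lfloor n^{\alpha'}\rfloor,
\]
so that $K^2\le n^{1-2\delta}$ and $K\le2n^\gamma p$. Let $\CG$ be the set of those $\sigma$ for which
\begin{equation}\label{good}
\|\pi_2^0(|f|)\|\le\tfrac14\e^{-\theta L}\qquad\text{and}\qquad\|\pi_p^0(|f|)\|\le\tfrac18.
\end{equation}
By (\ref{BC}) and (\ref{hyp}), $\P(\CG)\to1$. For $1\le k\le K$ put
\[
H_k=\pi_k(f)|_{V_k},\qquad P_k=1_{[1/2,\infty)}(|H_k|).
\]
We also regard $P_k$ as a projection in $\ell^2(X_k)$. Constants denoted by $C$ never depend on $n$, $k$ or $\sigma$.

\section{Estimation of $\|1_TP_k\|$.}

For an injective map $I:[q]\to[k]$ and $x\in X_k$, let $x_I=(x_{I(1)},\dots,x_{I(q)})$. For $T\subseteq X_q$, let $1_T^I$ be the function $x\mapsto1_T(x_I)$.

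\begin{lemma}\label{propagation}
Let $q\le k\le K$, $m\in\N$, $\rho>0$ and $T\subseteq X_q$, and put $T'=B_{mL}T$. Suppose that
\[
\|\pi_q^0(|f|)\|\le\frac\rho2\qquad\text{and}\qquad\|f\|_1\,\dens(T')\le\frac\rho2.
\]
Then for every $I$ and every $\psi$ in the range of $P_k$,
\[
\|1_T^I\psi\|\le\rho^m\|1_{T'}^IH_k^{-m}\psi\|,
\]
where the inverse is taken on the range of $P_k$. In particular, $\|1_T^IP_k\|\le(2\rho)^m$.
\end{lemma}

\proof On the constant functions $\pi_q(|f|)$ acts as the scalar $\|f\|_1$. Therefore
\[
\|1_{T'}\pi_q(|f|)1_{T'}\|\le\|\pi_q^0(|f|)\|+\|f\|_1\dens(T')\le\rho.
\]
For $\xi\in\ell^2(X_k)$ and $y\in X_q$ put $\xi^\sharp(y)=(\sum_{x_I=y}|\xi(x)|^2)^{1/2}$. By the triangle inequality, $(\pi_k(f)\xi)^\sharp\le\pi_q(|f|)\xi^\sharp$ pointwise. Hence $\|1_{T'}^I\pi_k(f)1_{T'}^I\|\le\rho$. Since $f$ is supported in $B_L$,
\[
1_T^I\pi_k(f)^m=1_T^I\big(1_{T'}^I\pi_k(f)1_{T'}^I\big)^m.
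\]
Apply this identity to $H_k^{-m}\psi$, which has norm at most $2^m\|\psi\|$.\qed

By (\ref{good}) and Lemma~\ref{levels}, when $\sigma\in\CG$ the first hypothesis of Lemma~\ref{propagation} holds in two cases: with $\rho=\frac12\e^{-\theta L}$ for $q\le2$, and with $\rho=\frac14$ for $q\le p$. In all applications below $\dens(T')$ is at most a fixed negative power of $n$, so the second hypothesis holds too. In the rest of this section we put
\[
m=\Big\lfloor\frac{\delta\log n}{4L\log d}\Big\rfloor.
\]
Then $d^{mL}\le n^{\delta/4}$ and $\e^{-\theta Lm}\le Cn^{-\kappa}$.

\begin{prop}\label{flat}
There is a sequence $\eps_n\to0$ such that for all $\sigma\in\CG$, all $k\le K$ and all $S\subseteq[n]$ with $k|S|\le n^{1-\delta}$,
\[
\big\|1_{\{x\,|\,[x]\cap S\ne\emptyset\}}P_k\big\|\le\eps_n.
\]
\end{prop}

\proof Put $S'=B_{mL}S$, so that $k|S'|\le n^{1-3\delta/4}$, and define
\[
\nu(x)=|[x]\cap S|,\qquad\nu'(x)=|[x]\cap S'|.
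\]
Apply Lemma~\ref{propagation} with $q=1$ and $\rho=\frac12\e^{-\theta L}$ to each of the $k$ coordinates, and add the squares of the resulting inequalities. This gives
\begin{equation}\label{growth}
\|\nu^{1/2}P_k\|^2\le Cn^{-2\kappa}\|\nu'^{\,1/2}P_k\|^2.
\end{equation}

To estimate the right-hand side, put $q=\min\{k,p\}$, so that $k/q\le2n^\gamma$. Fix an integer $A\ge4$ such that $2^{-Am}\le\frac1n$ for all large $n$. Let $T\subseteq X_q$ be the set of tuples with at least $A$ coordinates in $S'$. Then
\[
\dens(T)\le(q|S'|/n)^A\le n^{-3A\delta/4},\qquad\dens(B_{AmL}T)\le n^{-A\delta/2}.
\]
Lemma~\ref{propagation}, with $\rho=\frac14$ and with $Am$ in place of $m$, shows that $\|1_T^IP_k\|\le\frac1n$ for every $I$.

Now choose $I$ uniformly at random. The number of coordinates of $x_I$ in $S'$ is hypergeometric with mean $\nu'(x)q/k$, and its variance is at most its mean. If $\nu'(x)\ge2Ak/q$, Chebyshev's inequality therefore gives $x_I\in T$ with probability at least $\frac12$. Consequently
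\[
\nu'\le\frac{2Ak}q+2k\,\E_I\{1_T^I\},
\]
and $\|\nu'^{\,1/2}P_k\|^2\le4An^\gamma+1$. Since $\gamma<2\kappa$, the proposition follows from (\ref{growth}).\qed

For $R\in\N$ and $x\in X_k$, let $c_R(x)$ be the proportion of indices $a\in[k]$ such that some $x_b$ with $b\ne a$ lies within distance $R$ of $x_a$.

\begin{prop}\label{pairs}
For fixed $R$, $\|c_R^{1/2}P_k\|\to0$ as $n\to\infty$, uniformly in $\sigma\in\CG$ and $k\le K$.
\end{prop}

\proof For $q\ge2$ let $T_q\subseteq X_q$ be the set of tuples having two coordinates within distance $R$ of each other. Then $\dens(T_q)\le q^2d^R/(n-1)$. Hence, for $q\le K$,
\[
\dens(B_{mL}T_q)\le Cn^{-\delta}.
\]
If $k=1$, then $c_R=0$. If $2\le k\le n^\kappa$, we use that $c_R\le\frac1k\sum_I1_{T_2}^I$. Lemma~\ref{propagation} with $q=2$ gives $\|c_R^{1/2}P_k\|^2\le Ckn^{-2\kappa}\le Cn^{-\kappa}$.

Next let $k>n^\kappa$, and put $q=\min\{k,p\}$. Then $q^2/k\ge\frac14n^{\kappa-2\gamma}\to\infty$. By Lemma~\ref{propagation}, $\|1_{T_q}^IP_k\|\le2^{-m}$ for every $I$.

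Fix $\eps>0$, and suppose that $c_R(x)\ge\eps$. Join two indices if the corresponding coordinates of $x$ are within distance $R$. The resulting graph on $[k]$ has degrees less than $d^R$ and at least $\eps k$ non-isolated vertices. It therefore contains a matching with at least $\eps k/(2d^R)$ edges.

For uniformly random $I$, consider the number of edges of this matching which lie in the image of $I$. It is a sum of indicators with non-positive pairwise covariances, and its mean tends to infinity. By Chebyshev's inequality, $x_I\in T_q$ with probability at least $\frac12$ for large $n$. Thus $c_R\le\eps+2\,\E_I\{1_{T_q}^I\}$, and
\[
\|c_R^{1/2}P_k\|^2\le\eps+2\cdot4^{-m}.
\]
As $\eps$ was arbitrary, the proof is complete.\qed

\section{The master inequality.}

Put $H=\bigoplus_{k\le K}H_k$ and $\beta=K(\log n)^2$, and define
\[
Z=\e^{7\beta/8}+\Tr\e^{\beta H},\qquad\Psi_k(\sigma)=Z^{-1/2}\e^{\beta H_k/2}.
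\]
We extend $\Psi_k$ by zero on $V_k^\perp$, and regard it as a matrix with entries $\Psi_k(\sigma)(x,y)$, $x,y\in X_k$. For such matrices $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm. Note that $\sum_k\|\Psi_k\|_2^2\le1$, and put
\[
M_n=\sum_{k\le K}\E\{\|\Psi_k\|_2^2\}.
\]
If the largest eigenvalue of $H$ exceeds $1$, then $\sum_k\|\Psi_k\|_2^2\ge\frac12$. Hence
\begin{equation}\label{mass}
\P(\lambda_{\max}(H)>1)\le2M_n.
\end{equation}
Write $\Psi_k=\Psi_k^++\Psi_k^-$, where $\Psi_k^+=1_{[3/4,\infty)}(H_k)\Psi_k$. Then $P_k\Psi_k^+=\Psi_k^+$, and for every $\sigma$,
\begin{equation}\label{minus}
\sum_{k\le K}\|\Psi_k^-\|_2^2\le Kn^K\e^{-\beta/8}=o(1).
\end{equation}
The columns of $\Psi_k$ belong to $V_k$. Moreover, for every $\varrho\in S_n$,
\begin{equation}\label{equiv}
\Psi_k(\varrho\sigma\varrho^{-1})(\varrho x,\varrho y)=\Psi_k(\sigma)(x,y).
\end{equation}

Let $\sigma^{i,u,v}$ be the tuple obtained from $\sigma$ on replacing $\sigma_i$ by $\sigma_i\circ(u\,v)$. For $u=v$ this is $\sigma$ itself. We first estimate the total effect of such a change.

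\begin{lemma}\label{influence}
Let $(u\,v)$ be a uniformly distributed transposition, independent of $\sigma$. Then for each $i$,
\[
\sum_{k\le K}\E\big\{\|\Psi_k(\sigma)-\Psi_k(\sigma^{i,u,v})\|_2^2\big\}\le4L\|f\|_1\frac{\beta K}n.
\]
\end{lemma}

\proof Let $\hat H$ be the direct sum of $H$ and the $1\times1$ matrix $\frac78$. Then $D=Z^{-1}\e^{\beta\hat H}$ is a density matrix, and the $\Psi_k$ are diagonal blocks of $D^{1/2}$. We use primes for the objects belonging to $\sigma^{i,u,v}$. Jensen's inequality, applied in eigenbases of $D$ and $D'$, gives the second inequality in
\[
\|D^{1/2}-D'^{\,1/2}\|_2^2\le-2\log\Tr(D^{1/2}D'^{\,1/2})\le\Tr\big(D(\log D-\log D')\big).
\]
The right-hand side equals $\beta\,\Tr(D(\hat H-\hat H'))+\log Z'-\log Z$. Here $Z$ and $Z'$ have the same distribution, and $D$ does not depend on $(u\,v)$.

Fix $\sigma$, $w\in B_L$ and $x\in X_k$. The paths which read $w$ from the coordinates of $x$ use at most $kL$ edges. So $w(\sigma)x\ne w(\sigma^{i,u,v})x$ with probability at most $2kL/n$, and the same is true for $w^{-1}$. It follows that the matrix
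\[
\E_{u,v}\big\{\pi_k(w(\sigma))-\pi_k(w(\sigma^{i,u,v}))\big\}
\]
has absolute row and column sums at most $4kL/n$. Hence $\|\E_{u,v}\{\hat H-\hat H'\}\|\le4L\|f\|_1K/n$, and the lemma follows.\qed

For $R\in\N$ we define the local response by $I_n(R)=\sum_{i=1}^r\sum_{k\le K}I_{k,i}$, where
\[
I_{k,i}=\frac1{kn}\,\E\Big\{\sum_{x,y\in X_k}\ \sum_{u\in B_{R+1}[x]}\ \sum_{v\in[n]}\big|\Psi_k(\sigma)(x,y)-\Psi_k(\sigma^{i,u,v})(x,y)\big|^2\Big\}.
\]

\begin{masterineq}\label{master}
For every fixed $R\in\N$, as $n\to\infty$,
\[
I_n(R)\ge2R\,M_n-o(1).
\]
\end{masterineq}

\proof Put $R_0=2R+2$. For $x,y\in X_k$, $a\in[k]$ and $z\in[n]$, let $\CE=\CE(x,y,a,z)$ be the set of those $\sigma$ with the following two properties:
\begin{itemize}
\item[(a)] the $2|B_{R_0}|$ points $wx_a$ and $wz$, $w\in B_{R_0}$, are distinct;
\item[(b)] none of these points is a coordinate of $y$, or a coordinate $x_b$ with $b\ne a$.
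\end{itemize}
Let $x^{a,z}$ be the tuple $x$ with $x_a$ replaced by $z$, and put
\[
J_k=\frac1{kn}\sum_{x,y,a,z}\E\big\{1_\CE\,|\Psi_k(\sigma)(x,y)-\Psi_k(\sigma)(x^{a,z},y)|^2\big\}.
\]
The theorem follows from the two estimates
\begin{equation}\label{twoclaims}
R\,J_k\le\sum_iI_{k,i}\qquad\text{and}\qquad\sum_{k\le K}J_k\ge2M_n-o(1).
\end{equation}

{\it The first estimate.} Fix $x,y,a,z$, and let $1\le l\le R$. Let $\partial_l$ be the set of edges $\eta=\{w,gw\}$ of the Cayley tree of $F$ with $|w|=l$ and $|gw|=l+1$, where $g$ is a generator or the inverse of one.

For $\sigma\in\CE$ and $c\in\Z_2^{\partial_l}$, define $\sigma^c$ as follows: for every $\eta=\{w,gw\}$ with $c_\eta=1$, exchange the $g$-neighbours of the two points $wx_a$ and $wz$. By (a), the balls of radius $R_0$ around $x_a$ and $z$ are disjoint copies of a ball in the tree, and this operation merely exchanges corresponding branches of the two balls. Thus $\sigma^c\in\CE$, and $\sigma\mapsto\sigma^c$ is an action of $\Z_2^{\partial_l}$ on $\CE$. In particular it preserves the uniform measure.

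Let ${\bf1}$ be the element of $\Z_2^{\partial_l}$ with all entries equal to $1$. Then $\sigma^{\bf1}=\varrho\sigma\varrho^{-1}$, where $\varrho$ is the product of the disjoint transpositions $(wx_a\ \,wz)$, $w\in B_l$. By (b), $\varrho x=x^{a,z}$ and $\varrho y=y$. So (\ref{equiv}) gives
\[
\Psi_k(\sigma^{\bf1})(x,y)=\Psi_k(\sigma)(x^{a,z},y).
\]
Let $1_\eta$ denote the unit vectors of $\Z_2^{\partial_l}$. For any complex function $\phi$ on this group, Enflo's inequality states that
\[
\E_c\{|\phi(c)-\phi(c+{\bf1})|^2\}\le\sum_{\eta\in\partial_l}\E_c\{|\phi(c)-\phi(c+1_\eta)|^2\};
\]
it is immediate from the Walsh expansion of $\phi$. Take $\phi(c)=\Psi_k(\sigma^c)(x,y)$, and average over $\sigma\in\CE$. We obtain
\begin{equation}\label{cube}
\begin{split}
\E\big\{1_\CE\,&|\Psi_k(\sigma)(x,y)-\Psi_k(\sigma)(x^{a,z},y)|^2\big\}\\
&\le\sum_{\eta\in\partial_l}\E\big\{1_\CE\,|\Psi_k(\sigma)(x,y)-\Psi_k(\sigma^{1_\eta})(x,y)|^2\big\}.
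\end{split}
\end{equation}

Each $\eta$ can be written uniquely as $\{w',g_iw'\}$, and then $w'\in B_{R+1}$ and
\[
\sigma^{1_\eta}=\sigma^{i,u,v},\qquad u=w'x_a,\quad v=w'z.
\]
Fix $\sigma$, $x$ and $y$. The map $(a,\eta,z)\mapsto(i,u,v)$ is injective on the triples with $\eta\in\partial_1\cup\dots\cup\partial_R$ and $\sigma\in\CE(x,y,a,z)$. Indeed, by (b) the point $u$ determines $a$. By (a) it then determines $w'$, and hence $\eta$ and $z$ are determined. Summing (\ref{cube}) over $l,x,y,a,z$, we get the first estimate in (\ref{twoclaims}).

{\it The second estimate.} Fix $\sigma$, $y$, $a$ and the coordinates $x_b$, $b\ne a$. The function $\phi(z)=\Psi_k(\sigma)(x^{a,z},y)$ is defined on $n-k+1$ points, and it has sum zero because the columns of $\Psi_k$ lie in $V_k$. Hence
\[
\sum_{z,z'}|\phi(z)-\phi(z')|^2=2(n-k+1)\sum_z|\phi(z)|^2.
\]
Conditions (a) and (b) are symmetric in $x_a$ and $z$. Using $|\phi(z)-\phi(z')|^2\le2|\phi(z)|^2+2|\phi(z')|^2$ on the pairs where they fail, we find that
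\begin{equation}\label{Jk}
J_k\ge2\Big(1-\frac Kn\Big)\E\{\|\Psi_k\|_2^2\}-4\,\E\Big\{\sum_{x,y}\omega(x,y)|\Psi_k(x,y)|^2\Big\},
\end{equation}
where $\omega(x,y)\in[0,1]$ is the proportion of pairs $(a,z)\in[k]\times[n]$ for which $\sigma\notin\CE$.

Let $\CC$ be the set of points which are fixed by some $w\in B_{2R_0}\setminus\{1\}$. Reveal one edge at a time along the path which reads a given non-trivial reduced word from a given point. The path can only be closed if a newly revealed edge leads to a point already visited, and this has probability $O(\frac1n)$. Hence $\E\{|\CC|\}=O(1)$, and the event $\CG'=\CG\cap\{|\CC|\le\log n\}$ has probability $1-o(1)$. With $S_y=\CC\cup B_{R_0}[y]$ we have
\[
\omega(x,y)\le c_{R_0}(x)+1_{\{[x]\cap S_y\ne\emptyset\}}+\frac{|\CC|+2Kd^{2R_0}}n.
\]
On $\CG'$, $k|S_y|\le K(\log n+Kd^{R_0})\le n^{1-\delta}$. Propositions~\ref{flat} and~\ref{pairs} therefore apply to each column of $\Psi_k^+$, and they give
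\[
\sum_{x,y}\omega(x,y)|\Psi_k^+(x,y)|^2\le o(1)\,\|\Psi_k^+\|_2^2,
\]
uniformly in $k$ and $\sigma\in\CG'$. The matrices $\Psi_k^-$ are negligible by (\ref{minus}). The complement of $\CG'$ contributes at most $1-\P(\CG')$ to the sum over $k$ of the last expectation in (\ref{Jk}). This proves the second estimate in (\ref{twoclaims}).\qed

\section{Estimation of $I_n(R)$.}

\begin{thm}\label{upper}
For every $R\in\N$,
\[
\limsup_{n\to\infty}I_n(R)\le2^{13}\,r\,d^L\|f\|_1^2.
\]
\end{thm}

We prepare the proof by introducing many transpositions at once. Fix $R$, $i$ and a number $h$ with $0<h\le\frac1{4(R+2)}$. For $k\le K$ put $t=\lfloor hn/k\rfloor$. For large $n$ we have $t\ge hn/(2k)$.

Let $\tau=(\tau_1,\dots,\tau_t)$ be a uniformly distributed sequence of disjoint transpositions, independent of $\sigma$. For $b\in\Z_2^t$, let $\sigma^b$ be obtained from $\sigma$ on replacing $\sigma_i$ by $\sigma_i\tau_1^{b_1}\cdots\tau_t^{b_t}$. For each fixed $b$, the pair $(\sigma^b,\tau)$ has the same distribution as $(\sigma,\tau)$.

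Delete from the graph of $\sigma$ all $i$-edges whose tail is moved by one of the $\tau_j$, and call the remaining graph $\Gamma$. Put
\[
W_j=\supp\tau_j\cup\sigma_i(\supp\tau_j).
\]
Let $U_j$ be the set of points within distance $R+1$ of $W_j$ in $\Gamma$, and let $T_j$ be the set of $x\in X_k$ with $[x]\cap U_j\ne\emptyset$. None of $\Gamma$, $W_j$, $U_j$ and $T_j$ changes when $\sigma$ is replaced by $\sigma^b$. Moreover, $|U_j|\le4d^{R+1}$.

Consider the Walsh expansion
\[
\Phi(b):=\Psi_k(\sigma^b)=\sum_{S\subseteq[t]}(-1)^{\sum_{j\in S}b_j}\,\hat\Phi(S).
\]
The difference $D_j\Phi(b)=\frac12(\Phi(b)-\Phi(b+1_j))$ is the sum of the terms with $j\in S$. Let $N_S(x)$ be the number of $j\in S$ with $x\in T_j$. By Parseval's identity,
\begin{equation}\label{Q}
Q_k:=\sum_{j=1}^t\E\,\E_b\{\|1_{T_j}D_j\Phi(b)\|_2^2\}=\E\Big\{\sum_S\|N_S^{1/2}\hat\Phi(S)\|_2^2\Big\}.
\end{equation}

\begin{lemma}\label{Qlower}
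$Q_k\ge\frac h{16}\,I_{k,i}$.
\end{lemma}

\proof Write $\tau_1=(u\,v)$, where $(u,v)$ is a uniformly distributed pair of distinct points. By symmetry,
\[
Q_k=\frac t4\,\E\Big\{\sum_{x,y}1_{T_1}(x)\,\big|\Psi_k(\sigma)(x,y)-\Psi_k(\sigma^{i,u,v})(x,y)\big|^2\Big\}.
\]
Condition on $\sigma,u,v$, and suppose that $u\in B_{R+1}[x]$. Choose a shortest path from $[x]$ to $W_1$ in the graph of $\sigma$. It has at most $R+2$ vertices, and only the last one is in $W_1$. So none of its edges is deleted on account of $\tau_1$.

The probability that one of its vertices is moved by $\tau_2,\dots,\tau_t$ is at most $(R+2)\frac{2t}n\le\frac12$. If this does not happen, the path lies in $\Gamma$, and $x\in T_1$. Hence
\[
Q_k\ge\frac t8\cdot\frac{kn}{n(n-1)}\,I_{k,i}\ge\frac h{16}\,I_{k,i}.\qquad{\scriptstyle\blacksquare}
\]

Let $\mathcal A$ be the event that $\sigma^b\in\CG$ for at least one $b$. On $\mathcal A$, let $b^*$ be the first such $b$ in some fixed ordering, and let $H_*$ and $P_*$ be the operators $H_k$ and $P_k$ belonging to $\sigma^{b^*}$. These do not depend on the variable $b$. The next lemma bounds the component of $\Phi$ in the inner part of the spectrum of $H_*$, by a quantity which does not involve $R$.

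\begin{lemma}\label{inner}
For every $b\in\Z_2^t$,
\[
\E\big\{1_{\mathcal A}\,\|(1-P_*)\Psi_k^+(\sigma^b)\|_2^2\big\}\le128\,h\,d^L\|f\|_1^2\,\E\{\|\Psi_k\|_2^2\}.
\]
\end{lemma}

\proof Let $H_b$ be the operator $H_k$ belonging to $\sigma^b$, and put $\xi_l=H_b^{-l}\Psi_k^+(\sigma^b)$. Then $\xi_l$ is a function of $\sigma^b$ alone, and $\|\xi_l\|_2\le(\frac43)^l\|\Psi_k(\sigma^b)\|_2$. We have
\[
(1-P_*)\xi_l=(1-P_*)(H_b-H_*)\xi_{l+1}+H_*(1-P_*)\xi_{l+1}.
\]
Since $\|H_*(1-P_*)\|\le\frac12$ on $V_k$, iteration gives the convergent series
\begin{equation}\label{series}
(1-P_*)\xi_0=\sum_{l=0}^\infty H_*^l(1-P_*)(H_b-H_*)\xi_{l+1}.
\end{equation}

Let $T$ be the set of those $x$ for which $B_L[x]$, computed in the graph of $\sigma^b$, contains a point moved by one of the $\tau_j$. If $x\notin T$, all paths of length at most $L$ from $[x]$ in this graph lie in $\Gamma$. In that case $w(\sigma^b)x=w(\sigma^{b^*})x$ for all $w\in B_L$, whatever $b^*$ is. Therefore
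\[
\|(H_b-H_*)\xi_{l+1}\|_2\le2\|f\|_1\|1_T\xi_{l+1}\|_2.
\]
Given $\sigma^b$, each $x$ belongs to $T$ with probability at most $2tkd^L/n\le2hd^L$. By (\ref{series}) and Minkowski's inequality, the square root of the expectation in the lemma is at most
\[
2\|f\|_1(2hd^L)^{1/2}\sum_{l=0}^\infty2^{-l}\Big(\frac43\Big)^{l+1}\E\{\|\Psi_k\|_2^2\}^{1/2}.
\]
The sum over $l$ equals $4$, and the lemma follows.\qed

{\it Proof of Theorem~\ref{upper}.} Put $N=N_{[t]}$, and let $\chi_S$ be the indicator function of the set $\{x\,|\,N_S(x)\ge1\}$. Then
\[
N_S\le\chi_S+N(N-1).
\]
We insert this into (\ref{Q}) and sum over $k\le K$. Below, $o(1)$ refers to $n\to\infty$ with $h$ and $R$ fixed.

{\it The term $N(N-1)$.} This function does not depend on $S$. By Parseval's identity it contributes
\[
\E\,\E_b\{\|(N(N-1))^{1/2}\Phi(b)\|_2^2\}
\]
to $Q_k$. Fix $b$ and condition on $\sigma^b$. If $x\in T_j$, then $\tau_j$ moves a point of $B_{R+2}[x]$, which is a set of at most $kd^{R+2}$ points. So the conditional expectation of $N(x)(N(x)-1)$ is at most $8t^2k^2d^{2R+4}/n^2$. The total contribution of this term is thus at most $8h^2d^{2R+4}$.

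{\it The term $\chi_S$, outside $\mathcal A$.} Here $\sigma^b\notin\CG$ for all $b$. Since $\chi_S\le1$, the total contribution is at most
\[
\sum_{k\le K}\E\{1_{\{\sigma\notin\CG\}}\|\Psi_k\|_2^2\}\le1-\P(\CG)=o(1).
\]

{\it The term $\chi_S$, for large $S$.} Put $s=n^{1-\delta}/(4kd^{R+1})$. Then
\[
\sum_{|S|>s}\|\hat\Phi(S)\|_2^2\le\frac1s\sum_{j=1}^t\E_b\{\|D_j\Phi(b)\|_2^2\},
\]
and $t/(4s)\le hd^{R+1}n^\delta$. By Lemma~\ref{influence}, the total contribution of these sets is at most
\begin{equation}\label{large}
hd^{R+1}n^\delta\cdot4L\|f\|_1\frac{\beta K}n\le Cn^{-\delta}(\log n)^2=o(1).
\end{equation}

{\it The term $\chi_S$, for small $S$ and on $\mathcal A$.} If $|S|\le s$, then $k\,|\bigcup_{j\in S}U_j|\le n^{1-\delta}$. Proposition~\ref{flat}, applied to $\sigma^{b^*}$, gives $\|\chi_SP_*\|\le\eps_n$. Since $P_*$ does not depend on $b$, Parseval's identity yields
\begin{align*}
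\sum_{|S|\le s}\|\chi_S\hat\Phi(S)\|_2^2
&\le2\eps_n^2\sum_S\|\hat\Phi(S)\|_2^2+2\sum_S\|(1-P_*)\hat\Phi(S)\|_2^2\\
&\le\E_b\big\{2\eps_n^2\|\Phi(b)\|_2^2+4\|\Psi_k^-(\sigma^b)\|_2^2+4\|(1-P_*)\Psi_k^+(\sigma^b)\|_2^2\big\}.
\end{align*}
By (\ref{minus}) and Lemma~\ref{inner}, the total contribution is at most $512\,hd^L\|f\|_1^2+o(1)$.

Adding the four contributions and using Lemma~\ref{Qlower}, we arrive at
\[
\limsup_{n\to\infty}\sum_{k\le K}I_{k,i}\le16\big(512\,d^L\|f\|_1^2+8hd^{2R+4}\big).
\]
The left-hand side does not depend on $h$. Let $h\to0$, and sum over $i$.\qed

\section{The spectrum of $\pi_K^0(f)$.}

{\it Proof of Theorem~\ref{step}.} By Theorems~\ref{master} and~\ref{upper}, for every $R\in\N$,
\[
2R\,\limsup_{n\to\infty}M_n\le2^{13}\,r\,d^L\|f\|_1^2.
\]
Hence $M_n\to0$, and (\ref{mass}) shows that $\P(\lambda_{\max}(H)>1)\to0$. The hypotheses (\ref{hyp}) are unchanged when $f$ is replaced by $-f$. So $\P(\|H\|>1)\to0$. By Lemma~\ref{levels}, $\|H\|=\|\pi_K^0(f)\|$, and thus $\|f\|_{(\alpha)}\le1$.\qed

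{\it Proof of Theorem~A.} For $1\le k\le n^\alpha$, Lemma~\ref{levels} gives
\[
\|\pi_1^0(f)\|\le\|\pi_k^0(f)\|\le\|\pi_{\lfloor n^\alpha\rfloor}^0(f)\|.
\]
The left-hand side converges in probability to $\|\lambda(f)\|$, by (\ref{BC}). By Proposition~\ref{reduction}, for each $\eps>0$ the right-hand side is at most $\|\lambda(f)\|+\eps$ with probability tending to one.\qed

\begin{remark}\label{half}
The Gibbs state singles out the outliers only if $\beta$ exceeds the logarithm of the dimension, which is of order $K\log n$. A single transposition changes the energy by about $K/n$. The estimate (\ref{large}) needs the product of these two quantities to be small. For this reason the present argument stops at the exponent $\frac12$. We do not claim that the conclusion of Theorem~A fails beyond it.
\end{remark}

\section{Irreducible representations.}

\begin{lemma}\label{young}
Let $\alpha<\alpha_1<\frac12$ and $K=\lfloor n^{\alpha_1}\rfloor$. For large $n$, if $\pi$ is an irreducible representation of $S_n$ with $1<\dim\pi\le\exp(n^\alpha)$, then $\pi$ or $\pi\otimes{\rm sgn}$ occurs in $\pi_K^0$.
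\end{lemma}

\proof Tensoring with the sign transposes the Young diagram $\mu$ of $\pi$. We may therefore assume that the first row is at least as long as the first column. Then $\mu_1\ge\sqrt n\ge2K$.

Suppose that $n-\mu_1\ge K$. Then $\mu$ contains a diagram with $2K$ boxes in the first row and $K$ boxes below it. This diagram has at least $\binom{2K}K$ standard tableaux: put $1,\dots,K$ in the first $K$ boxes of the first row, and use any $K$ of the remaining $2K$ numbers for the lower rows. By the branching rule $\dim\pi\ge2^K>\exp(n^\alpha)$, which is a contradiction.

Hence $1\le n-\mu_1<K$, and $\pi$ occurs in $\pi_K^0$ by Young's rule.\qed

{\it Proof of Theorem~B.} We have $(\pi\otimes{\rm sgn})(f)=\pi(\chi f)$, where $\chi(w)={\rm sgn}\,w(\sigma)$ is one of the $2^r$ homomorphisms $F\to\{\pm1\}$, and $\chi f$ is the pointwise product. For each such homomorphism, $\|\lambda(\chi f)\|=\|\lambda(f)\|$. Theorem~A and Lemma~\ref{young} therefore imply that for all $f$ and $\eps>0$,
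\begin{equation}\label{ub}
\lim_{n\to\infty}\P\big(\max_\pi\|\pi(f)\|>\|\lambda(f)\|+\eps\big)=0.
\end{equation}

The lower bound follows by a standard argument (cf.\ \cite{vH}) from Powers' theorem that $C_{red}^*(F)$ is simple \cite{Po}. Suppose that it fails for some $f_0$. Let $f_1,f_2,\dots$ enumerate the elements of $\C[F]$ whose coefficients have rational real and imaginary parts. By (\ref{ub}) there are $\eps>0$, integers $n_j$, realizations of $\sigma$ and representations $\pi^{(j)}$ of $S_{n_j}$ such that
\[
\|\pi^{(j)}(f_0)\|\le\|\lambda(f_0)\|-\eps,\qquad\|\pi^{(j)}(f_l)\|\le\|\lambda(f_l)\|+\tfrac1j,\quad(1\le l\le j).
\]
Then $f\mapsto\limsup_j\|\pi^{(j)}(f)\|$ is a $C^*$-seminorm on $\C[F]$. It is dominated by the reduced norm and takes the value $1$ at the unit. By simplicity it equals the reduced norm, contrary to the first of the two inequalities.\qed

\end{document}
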